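\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks=false]{hyperref}

\title{Cobham's Theorem for Arbitrary Expanding Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\CP}{\mathcal P}
\newcommand{\CO}{\mathcal O}
\newcommand{\wh}{\widehat}
\newcommand{\Qp}{\overline{\BQ}_p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We determine all pairs of expanding integer matrices $F,G$ for which every subset of $\BZ^d$ that is both $F$-automatic and $G$-automatic is Presburger definable, and for these pairs we describe the sets that occur. The matrices need not commute or be diagonalizable, and their eigenvalues may have different moduli. Special cases include the Cobham--Semenov Theorem, the recent theorems of Burnett for commuting matrices, and the theorem of Chiera and Safer for number fields. We also classify the Presburger definable $F$-automatic sets for every expanding $F$.
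\end{abstract}

\maketitle

\section{Introduction}
Notation and background are collected in Section 2.

Our starting point is the following result of Cobham \cite{Cobham}.

\begin{thm}
If $k,\ell\geq 2$ are integers with no common positive power, then the only subsets of $\BN$ that are automatic in base $k$ and in base $\ell$ are the ultimately periodic ones.
\end{thm}

Semenov \cite{Semenov} proved the analogue for $\BN^d$, in which the conclusion becomes definability in Presburger arithmetic. Shorter proofs were found by Muchnik \cite{Muchnik} and, in dimension one, by Krebs \cite{Krebs}. On $\BZ^d$ it is natural to allow as a base any \emph{expanding} integer matrix, that is, one whose complex eigenvalues all have modulus greater than $1$ (see \cite{BM,Hawthorne}). Hansel and Safer \cite{HS} conjectured a Cobham theorem for the Gaussian bases $-p+i$, and Bustos-Gajardo, Fokkink, and Yassawi \cite{BFY} proved it, together with its extension to other Gaussian bases.

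Two recent papers go further. Burnett \cite{Burnett} treats commuting diagonalizable matrices $F$ and $G$ whose eigenvalues have constant moduli $\lambda$ and $\mu$, with $\lambda,\mu$ multiplicatively independent. He obtains ultimate periodicity when the powers of $F$ have no non-trivial rational invariant subspace, and Presburger definability when $F$ has distinct eigenvalues with no ratio a root of unity. Chiera and Safer \cite{CS} treat expanding bases $\alpha,\beta$ in a number field $K\neq\BQ$, and hence commuting matrices that generate a field of degree $d$. They show that ultimate periodicity holds exactly when $\BQ(\alpha^a,\beta^b)=K$ and $(\alpha^a)\neq(\beta^b)$ for all $a,b\geq1$. All of these results concern commuting, diagonalizable bases. We settle the problem for every pair of expanding matrices.

\begin{defn}\label{maindef}
Let $F,G\in M_{d\times d}(\BZ)$ be expanding.
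\begin{itemize}
\item A subspace of $\BQ^d$ is \emph{stable} if it is invariant under a positive power of $F$ and a positive power of $G$.
\item $F$ and $G$ are \emph{dependent} if there are $a,b\geq1$ and subspaces $W'\subsetneq W\subseteq\BQ^d$, invariant under $F^a$ and $G^b$, such that $\Lambda'=(W\cap\BZ^d)/(W'\cap\BZ^d)$ satisfies
\[
F^{an}\Lambda'=G^{bn}\Lambda'\quad\text{for all }n\geq0.
\]
Otherwise they are \emph{independent}.
\item A subset of $\BZ^d$ is \emph{$(F,G)$-polyhedral} if it is a finite Boolean combination of sets $v+\{x\in H:\ell(x)\geq0\}$, where $v\in\BZ^d$, $H$ is a subgroup of $\BZ^d$ whose span $W$ is stable, and $\ell:W\to\BQ$ is a linear form, possibly zero, whose kernel is stable.
\end{itemize}
\end{defn}

For $d=1$, and for scalar matrices, independence is the usual multiplicative independence. Our main result is the following.

\begin{thm}\label{main}
Let $F,G\in M_{d\times d}(\BZ)$ be expanding.
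\begin{enumerate}
\item If $F$ and $G$ are independent, then a set $A\subseteq\BZ^d$ is both $F$-automatic and $G$-automatic if and only if it is $(F,G)$-polyhedral. In particular, every such set is Presburger definable.
\item If $F$ and $G$ are dependent, then some set is both $F$-automatic and $G$-automatic but is not Presburger definable.
\end{enumerate}
\end{thm}

The last step of the proof also removes the spectral hypotheses from the classification in \cite[Section 5]{Burnett}.

\begin{thm}\label{single}
Let $F\in M_{d\times d}(\BZ)$ be expanding. A Presburger definable subset of $\BZ^d$ is $F$-automatic if and only if it is $(F,F)$-polyhedral.
\end{thm}

The method of \cite{Krebs,BFY,Burnett} requires powers $F^m$ and $G^n$ that are close to one another, and in general there are none. We work instead in the profinite completion of $\BZ^d$. We attach to a set a group of rational matrices, in such a way that the set is $F$-automatic exactly when a power of $F$ lies in the group. This lets us use arbitrary words in powers of $F^{\pm1}$ and $G^{\pm1}$ as new bases.

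Several of our steps have counterparts in \cite{CS}. Chiera and Safer pass to differences and to closures with empty interior, find a common centre for affine symmetries, and transfer automaticity to integral quotients of powers of the two bases. Lemma \ref{balanced} is a non-commutative replacement for these quotients, and uses the technique of dominant eigenvalues familiar from \cite{Tits}. Combining two bases to separate primes also occurs for Mahler equations \cite{AB}. The example proving Theorem \ref{main}(2) is adapted from \cite{CS}. Related groups of linear symmetries are studied in \cite{CP,Kwapisz}, and we recover a set from its boundaries as Muchnik does \cite{Muchnik}.

Section 2 introduces the symmetry group, and Section 3 derives the arithmetic consequences of independence. Section 4 studies compact automatic sets. In Section 5 we show that a set automatic in both bases has a closure which is a finite union of cosets. Section 6 proves Theorems \ref{main} and \ref{single}, and Section 7 gives applications.

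\section{Preliminaries and Notation}

A \emph{digit set} for an expanding $F\in M_{d\times d}(\BZ)$ is a finite set $D\subset\BZ^d$ containing $0$ such that every vector equals $[w]_F=\sum_j F^jd_j$ for some word $w=d_{n-1}\cdots d_0$ over $D$. One is obtained from a residue system modulo $F\BZ^d$ by adjoining the integer points of a large ball, since $F^{-1}$ contracts in a suitable norm. A set $A$ is \emph{$(D,F)$-automatic} if $\{w:[w]_F\in A\}$ is a regular language. Lemma \ref{criterion} shows that $D$ plays no role. A sequence with finitely many values is automatic when its fibres are.

We use two standard descriptions of Presburger definable sets: they are the Boolean combinations of congruences and linear inequalities, and they are the finite unions of sets $v+\BN w_1+\cdots+\BN w_k$ \cite{GS}.

To allow induction, we work in a finite-dimensional $\BQ$-vector space $V$. A \emph{lattice} is a finitely generated subgroup spanning $V$, and \emph{bounded} refers to a Euclidean norm. The expanding maps $F$ and $G$ send a fixed lattice $\Lambda$ into itself. Independence and stability are unaffected by rescaling $\Lambda$ or by replacing $F,G$ with positive powers.

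After such a replacement we may, and always do, assume that $\langle F\rangle$ and $\langle G\rangle$ have connected Zariski closures. A subspace invariant under a positive power of $F$ is then invariant under $F$, and likewise for $G$. So the stable subspaces are those invariant under $\Gamma=\langle F,G\rangle\leq\GL(V)$. Moreover $\Gamma$ is irreducible in the Zariski topology, since connected algebraic groups generate a connected group \cite[Proposition 2.2]{Borel}. This normalization, and independence, pass to further powers, to stable subspaces, and to quotients by them, with the induced lattices.

Put $\wh V=V\otimes\wh\BZ$, the restricted product of the spaces $V_p=V\otimes\BQ_p$. The closure in $\wh V$ of a finitely generated subgroup $H\leq V$ is $\wh H=H\otimes\wh\BZ$, and $V\cap\wh H=H$. A \emph{box} is a set $r+\wh H$ with $r\in V$ and $H$ a lattice. Boxes are compact, open, and form a basis of the topology, and $\wh V=V+\wh H$ for each lattice $H$. A \emph{piece} of a set is a non-empty intersection of it with a box. We write $\Stab(X)=\{l\in\wh V:X+l=X\}$, and call the elements of $V\cap\Stab(X)$ the \emph{periods} of $X$.

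Call $\gamma\in\GL(V)$ \emph{integral} if $\gamma L\subseteq L$ for some lattice $L$, or equivalently if its eigenvalues are algebraic integers. Separating, at every prime, the eigenvalues of positive valuation from those of valuation zero gives
\[
\wh V=C_\gamma\oplus N_\gamma .
\]
This decomposition induces one of $\wh L$, and is compatible with invariant subspaces and quotients. The powers of $\gamma$ tend to $0$ uniformly on compact subsets of $C_\gamma$, and $\gamma$ is bijective on $\wh L\cap N_\gamma=\bigcap_n\gamma^n\wh L$. The subspace $V^u_\gamma=V\cap N_\gamma$ is the sum of the primary components of $\gamma$ whose eigenvalues are algebraic units. Let $E_\gamma$ be the sum of the other primary components, and let $e_\gamma$ be the projection onto $V_\gamma^u$ along $E_\gamma$. It is a polynomial in any positive power of $\gamma$. If $\gamma$ is expanding, then $V^u_\gamma=0$.

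\begin{defn}
For a relatively compact set $X\subseteq\wh V$ and a lattice $H$, let
\[
\CP_H(X)=\{(X-r)\cap\wh H:r\in V\}.
\]
This is a finite union of orbits under translation by $H$. Write $X\approx Y$ if $\CP_H(X)=\CP_H(Y)$ for some lattice $H$, and hence for all smaller lattices. Put
\[
\Sym(X)=\{\delta\in\GL(V):\delta X\approx X\}.
\]
\end{defn}

The relation $\approx$ is an equivalence relation preserved by $\GL(V)$, so $\Sym(X)$ is a group.

\begin{lemma}\label{types}
Suppose that $\gamma L\subseteq L$ for a lattice $L$, and that $\gamma^a\in\Sym(X)$ for some $a\geq1$. If $H=ML$ with $M$ sufficiently divisible, then $\bigcup_{n\geq0}\CP_H(\gamma^{-n}X)$ is a finite union of $H$-orbits.
\end{lemma}

\begin{proof}
Take $M$ such that $\CP_H(\gamma^{-a}X)=\CP_H(X)$. For any $Y$ we have
\[
(\gamma^{-1}Y-r)\cap\wh H=\gamma^{-1}\big((Y-\gamma r)\cap\wh H\big)\cap\wh H,
\]
so $\CP_H(Y)$ determines $\CP_H(\gamma^{-1}Y)$. Hence $\CP_H(\gamma^{-n}X)$ is periodic in $n$.
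\end{proof}

Apart from condition (a), the next lemma is the usual kernel criterion (compare \cite{BM,Hawthorne,CS}).

\begin{lemma}\label{criterion}
For relatively compact $X\subseteq\wh V$ and expanding $F$, the following are equivalent.
\begin{enumerate}
\item[(a)] $F^a\in\Sym(X)$ for some $a\geq1$.
\item[(b)] For every lattice $H$ and bounded $K\subseteq V$, there are only finitely many sets $(F^{-n}X-r)\cap\wh H$ with $n\geq0$ and $r\in K$.
\item[(c)] For some lattice $H\supseteq FH$, the family $\bigcup_{n\geq0}\CP_H(F^{-n}X)$ is a finite union of $H$-orbits.
\end{enumerate}
If $X\subseteq\BZ^d$ and $D$ is any digit set, they hold if and only if $X$ is $(D,F)$-automatic.
\end{lemma}

\begin{proof}
Lemma \ref{types} shows that (a) implies (c). If (c) holds, two of the families $\CP_H(F^{-n}X)$ coincide, which gives (a). Since $V/H$ has a bounded set of representatives, (b) implies (c).

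Assume (c), and let $P_1,\dots,P_k$ represent the orbits. Call $r$ \emph{good at level $n$} if $(F^{-n}X-r)\cap\wh H$ is one of the $P_i$. For each $i$ and each class in $H/FH$, choose $s$ in the class such that $F^{-1}(P_i-s)\cap\wh H$ is one of the $P_j$. If $r$ is good at level $n$ and gives $P_i$, then $F^{-1}(r+s)$ is good at level $n+1$ for each $s$ chosen for $i$. Every class in $V/H$ has a representative good at level $0$ in a fixed bounded set. By induction, every class has a representative good at level $n$ of the form $F^{-n}r_0+\sum_{j=1}^nF^{-j}s_j$, with $r_0$ in that set and the $s_j$ among the chosen vectors. These representatives are uniformly bounded. So every set in (b) is a translate of some $P_i$ by a bounded element of $H$. This proves (b) for $H$, and hence for every lattice, since any box is covered by finitely many cosets of $\wh H$.

Finally let $X\subseteq\BZ^d$. By the Myhill--Nerode Theorem, applied to reversed words, $X$ is $(D,F)$-automatic if and only if there are finitely many sets $\{x\in\BZ^d:F^{|w|}x+[w]_F\in X\}$. The vectors $F^{-|w|}[w]_F$ are bounded, so (b) implies this. The values of words of length $n$ meet every class modulo $F^n\BZ^d$, so this implies (c) with $H=\BZ^d$.
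\end{proof}

We call any relatively compact $X\subseteq\wh V$ satisfying these conditions \emph{$F$-automatic}. By (a), the notion is unchanged when $F$ is replaced by a power. We call $X$ \emph{doubly automatic} if it is $F$-automatic and $G$-automatic.

\begin{lemma}\label{closure}
Let $W$ be a stable subspace.
\begin{enumerate}
\item Doubly automatic sets are closed under finite unions, intersections, differences, translation by $V$, and topological closure.
\item A subset of $\wh W$ is doubly automatic in $\wh W$ if and only if it is so in $\wh V$. The image in $\wh{V/W}$ of a doubly automatic set is doubly automatic.
\item Polyhedral sets and boxes are doubly automatic. Hence so are the pieces of a doubly automatic set.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat $F$. The Boolean operations are handled by (b), and translations by (a). Suppose that an operation $X\mapsto X'$ commutes with translation by $V$ and with $\delta\in\GL(V)$, and is \emph{local}, meaning that $X\cap B$ determines $X'\cap B$ for each box $B$. Then it preserves $\approx$, and so
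\begin{equation}\label{local}
\delta\in\Sym(X)\implies\delta\in\Sym(X').
\end{equation}
This applies to closure, and (1) follows.

If $X\subseteq\wh W$, the non-empty members of $\CP_H(F^{-n}X)$ are the $H$-translates of those computed in $W$ with the lattice $H\cap W$. So (c) holds in $V$ if and only if it holds in $W$. Next let $\rho:V\to V/W$ be the projection, and let $K_W$ be a bounded set of representatives for $W/(W\cap H)$. Then
\[
(F^{-n}\rho X-\rho r)\cap\rho\wh H=\bigcup_{w\in K_W}\rho\big((F^{-n}X-r-w)\cap\wh H\big),
\]
so (b) passes to $\rho X$.

For (3), by (1) and (2) it suffices to treat $X=\{x\in H:\ell(x)\geq0\}$, with $H$ a lattice in $V$ and $\ker\ell$ stable. Then $\ell\circ F^2$ is a positive multiple of $\ell$, so $F^2X=\{x\in F^2H:\ell(x)\geq0\}$. For a lattice $L\subseteq H\cap F^2H$, both $\CP_L(X)$ and $\CP_L(F^2X)$ consist of $\emptyset$ and the sets $\{x\in L:\ell(x)\geq b\}$ with $b\in\BQ$. Thus $F^2\in\Sym(X)$. Boxes are closures of translates of lattices.
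\end{proof}

\section{Consequences of Independence}

Let $v_p$ be the valuation on $\Qp$ with $v_p(p)=1$. Composition factors are taken for the action of $\Gamma$. We begin with a test for dependence.

\begin{lemma}\label{spectral}
Suppose that $V\neq0$ has no stable subspaces other than $0$ and $V$, and let $\theta>0$. Suppose that on each composition factor $S$ of $V\otimes\Qp$, for each prime $p$, the eigenvalues of $G$ have a common valuation $\beta_S$ and those of $F$ all have valuation $\theta\beta_S$. Then $F$ and $G$ are dependent.
\end{lemma}

\begin{proof}
Some $\beta_S$ is non-zero because $|\det G|>1$, so $\theta$ is rational. Choose $a,b\geq1$ with $b=a\theta$ and with every $b\beta_S$ an integer. Fix a prime $p$ dividing $\det F\det G$. Since $V$ is irreducible and we are in characteristic zero, $V\otimes\Qp$ is a direct sum of irreducible modules $S$, all defined over a finite extension of $\BQ_p$ with valuation ring $\CO$.

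Let $z$ act on each $S$ as the scalar $p^{b\beta_S}$. Then $z$ commutes with $F$ and $G$. The maps $z^{-1}F^a$ and $z^{-1}G^b$ have unit eigenvalues, so each generates a relatively compact group. Hence for sufficiently divisible $k$ their $k$th powers lie in the open subgroup $\GL(\Lambda\otimes\CO)$, and
\[
F^{akn}(\Lambda\otimes\CO)=z^{kn}(\Lambda\otimes\CO)=G^{bkn}(\Lambda\otimes\CO)\qquad(n\geq0).
\]
One $k$ serves for all these $p$, and at the other primes $F$ and $G$ are automorphisms of $\Lambda\otimes\BZ_p$. Thus $F^{akn}\Lambda=G^{bkn}\Lambda$ for all $n$.
\end{proof}

\emph{From here until the end of Section 5, $F$ and $G$ are independent.}

\begin{lemma}\label{apart}
Let $V\neq0$ and $M\geq1$. Only finitely many $(n,m)\in\BN^2$ satisfy both $MF^n\Lambda\subseteq G^m\Lambda$ and $MG^m\Lambda\subseteq F^n\Lambda$.
\end{lemma}

\begin{proof}
By intersecting with a minimal non-zero stable subspace, we may assume that $V$ is irreducible. Suppose there are infinitely many such pairs. Comparing indices shows that, along them, $n,m\to\infty$ and $m/n\to\theta=\log|\det F|/\log|\det G|$.

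Fix $p$ and a non-zero $x\in V\otimes\Qp$, and extend $v_p$ to vectors by taking the minimum over coordinates. The maps $G^{-m}F^n$ and their inverses are $p$-adically bounded, so $v_p(F^nx)=v_p(G^mx)+O(1)$. Now $v_p(F^nx)/n$ tends to the least valuation of an eigenvalue of $F$ in whose generalized eigenspace $x$ has a non-zero component, and similarly for $G$. Therefore, for each real $s$, the generalized eigenspaces of $F$ with valuation at least $\theta s$ have the same sum as those of $G$ with valuation at least $s$. This sum is $\Gamma$-invariant, so it meets each irreducible summand of $V\otimes\Qp$ in $0$ or in the whole summand. Lemma \ref{spectral} now contradicts independence.
\end{proof}

For the bases $6$ and $12$, the next lemma amounts to using the base $12/6=2$.

\begin{lemma}\label{balanced}
Let $V\neq0$, and suppose that $N_F=N_G=N$. Then there is an integral $\gamma\in\Gamma$ such that $N_\gamma\not\subseteq N$ and $|\det(\gamma|_W)|>1$ for every non-zero stable subspace $W$.
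\end{lemma}

\begin{proof}
Let $N_p\subseteq V_p$ be the component of $N$ at $p$. Both $F$ and $G$ act bijectively on $N_p\cap\wh\Lambda$, so every element of $\Gamma$ has unit eigenvalues on $N_p$. Let $I$ be the collection of composition factors of the modules $(V_p/N_p)\otimes\Qp$, over all $p$. It is finite and non-empty. For $S\in I$, let $\alpha_S>0$ be the greatest valuation of an eigenvalue of $F$ on $S$, and let $\beta_S>0$ be the least valuation of an eigenvalue of $G$ on $S$.

For a $p$-adic matrix $T$ with integral eigenvalues, at least one of which is a unit, $T^{j!}$ converges to a non-zero idempotent, and each neighbourhood of the limit contains all positive powers of some $T^{j!}$. Hence there are non-zero idempotents $P_S,Q_S$ on $S$ such that $p^{n\alpha_S}F^{-n}$ and $p^{-m\beta_S}G^m$ are as close as we wish to $P_S$ and $Q_S$, for all sufficiently divisible positive $n$ and $m$.

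By Burnside's Theorem, the image of $\Gamma$ spans $\operatorname{End}(S)$. So the zeros of $(w_0,w_1)\mapsto\tr(w_0P_Sw_1Q_S)$ form a proper Zariski closed subset of $\Gamma\times\Gamma$. As $\Gamma\times\Gamma$ is irreducible, we can fix $w_0,w_1\in\Gamma$ for which no $T_S=w_0P_Sw_1Q_S$ is nilpotent. Let $\kappa_S$ be the least valuation of an eigenvalue of $T_S$.

After division by an eigenvalue of valuation $\kappa_S$, the map $T_S$ has, in a suitable basis, integral entries and a non-nilpotent reduction. Any product of matrices with that same reduction has integral entries and a non-nilpotent reduction. So for any product of $k$ matrices in a certain neighbourhood of $T_S$, the least valuation of an eigenvalue is $k\kappa_S$. It follows that there is $q\geq1$ with the following property. If $n_i,m_i$ $(1\leq i\leq k)$ are positive multiples of $q$, with averages $x$ and $y$ respectively, then
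\[
\gamma=\prod_{i=1}^k w_0F^{-n_i}w_1G^{m_i}
\]
has least eigenvalue valuation $k(\kappa_S-\alpha_Sx+\beta_Sy)$ on each $S\in I$. Any rational $x,y\geq q$ can be obtained in this way. Take $x$ to be a large integer and
\[
y=\max_{S\in I}\frac{\alpha_Sx-\kappa_S}{\beta_S}.
\]
The eigenvalues of $\gamma$ are then integral at every prime, and one of them is a unit on some $S\in I$. So $\gamma$ is integral and $N_\gamma\not\subseteq N$. As $x\to\infty$, we have $y/x\to\theta=\max_S\alpha_S/\beta_S$.

Let $V'$ be a composition factor of $V$ over $\BQ$. Taking determinants on $V'$,
\[
\tfrac1k\log|\det\gamma|=\log|\det w_0w_1|-x\log|\det F|+y\log|\det G|.
\]
Suppose that this vanishes for arbitrarily large $x$. Then $\log|\det F|=\theta\log|\det G|$ on $V'$. Put $\alpha_S=\beta_S=0$ for the composition factors of $N_p\otimes\Qp$. Each composition factor $S$ of $V'\otimes\Qp$ satisfies
\[
v_p(\det F|_S)\leq\alpha_S\dim S\leq\theta\beta_S\dim S\leq\theta\,v_p(\det G|_S).
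\]
Multiplying by $\log p$ and summing over $p$ and $S$ shows that equality holds throughout. Lemma \ref{spectral}, applied to $V'$, contradicts independence. So for large $x$ the non-zero integer $\det(\gamma|_{V'})$ differs from $\pm1$ for every $V'$, which proves the lemma.
\end{proof}

\section{Compact Automatic Sets}

The aim of this section is the following local statement.

\begin{thm}\label{localthm}
Let $Z\subseteq\wh V$ be non-empty, compact, and doubly automatic, with empty interior. Then there are a piece $Y$ of $Z$, a point $c\in V$, and a stable subspace $W\neq V$ such that
\[
Y-c\subseteq(\wh W+N_F)\cap(\wh W+N_G).
\]
\end{thm}

We first isolate the pieces that come from terminal components of an automaton.

\begin{defn}
Let $\gamma L\subseteq L$, let $B=r+\wh L$ be a box, and let $Y=Z\cap B$ be a piece of a compact set $Z$. A \emph{loop} is a map $\varphi(x)=\gamma^nx+t$, with $n\geq1$ and $t\in V$, such that $\varphi(B)\subseteq B$ and $\varphi(Y)=Y\cap\varphi(B)$. We call $Y$ \emph{$\gamma$-recurrent} if, for all $y\in Y$ and $k\geq1$, there is a loop with $n\geq k$ and $\varphi(B)\subseteq y+\gamma^k\wh L$.
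\end{defn}

A composition of loops is a loop. For loops $\varphi$ and $\psi$, the difference $\varphi\psi-\psi\varphi$ is a constant vector, and it lies in $(Y-Y)\cap V$.

\begin{lemma}\label{recurrent}
If $\gamma$ is integral and a positive power of $\gamma$ lies in $\Sym(Z)$, then every piece of $Z$ contains a $\gamma$-recurrent piece.
\end{lemma}

\begin{proof}
Take $H$ as in Lemma \ref{types}, so small that the given piece contains a piece $Z\cap(r_0+\wh H)$. A \emph{cell of level $n$} is a box $r+\gamma^n\wh H\subseteq r_0+\wh H$ that meets $Z$. Its \emph{type} is the $H$-orbit of $\gamma^{-n}(Z-r)\cap\wh H$, and its \emph{descendants} are the cells of level at least $n$ that it contains. There are finitely many types. Choose a cell $B$ for which the set of types of descendants is minimal. Every descendant of $B$ then has a descendant $B'$ of the same type as $B$. If $B'$ lies $n$ levels below $B$, equality of types gives a map $x\mapsto\gamma^nx+t$, with $t\in V$, carrying $B$ onto $B'$ and $Z\cap B$ onto $Z\cap B'$. So $Z\cap B$ is $\gamma$-recurrent.
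\end{proof}

\begin{lemma}\label{centre}
Let $Y$ be $\gamma$-recurrent. Let $W\supseteq V_\gamma^u$ be a subspace of $V$ that is invariant under the linear parts of all loops and contains all vectors $\varphi\psi-\psi\varphi$. Then $Y-Y\subseteq\wh W+N_\gamma$.
\end{lemma}

\begin{proof}
The loops commute on $V/W$. Each has a unique fixed point there, because $W\supseteq V^u_\gamma$. So they have a common fixed point $c+W$, with $c\in V$. Given $y\in Y$ and $k\geq1$, a loop as in the definition gives
\[
y-c\in W+\gamma^n(r-c)+\gamma^k\wh L\quad\text{with }n\geq k.
\]
Project to $C_\gamma$ and let $k\to\infty$. This projection preserves the closed subspace $\wh W$, so the component of $y-c$ in $C_\gamma$ lies in $\wh W$.
\end{proof}

\begin{lemma}\label{product}
Let $Y$ be $\gamma$-recurrent, and suppose that $(Y-Y)\cap V$ spans $V$. Then:
\begin{enumerate}
\item every vector in $N_\gamma\cap\wh{E_\gamma}$ has a positive integer multiple in $\Stab(Y)$;
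\item $e_\gamma x+(1-e_\gamma)y\in Y$ for all $x,y\in Y$ with $x-y$ in a certain neighbourhood of $0$ in $\wh V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $N_\gamma$ along $C_\gamma$. A loop $\varphi$ induces an affine bijection of $\pi B$, which permutes the finitely many cosets of $M\pi\wh L$ in $\pi B$ for every $M$. It maps the compact set $\pi Y$ into itself, and hence, by counting cosets, onto itself. Thus $\pi\varphi(Y)=\pi Y$. By recurrence, $Y\cap(y+\gamma^k\wh L)$ projects onto $\pi Y$ for all $y\in Y$ and all $k$. By compactness so does $Y\cap(y+\pi\wh L)$. That is,
\begin{equation}\label{split}
\pi x+(1-\pi)y\in Y\qquad(x,y\in Y).
\end{equation}

Let $T\leq V$ be the group of translations in the affine group generated by the loops. That affine group preserves $\pi Y$, so \eqref{split} gives $\pi T\subseteq\Stab(Y)$. The subspace $\BQ T$ is invariant under the linear parts of the loops, so Lemma \ref{centre} applies to $W=\BQ T+V^u_\gamma$. These linear parts have no algebraic unit as an eigenvalue on $V/W$, and therefore $V\cap(\wh W+N_\gamma)=W$. The spanning hypothesis now gives $W=V$. Since $e_\gamma$ is a polynomial in the linear part of any loop,
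\[
\BQ T\supseteq(1-e_\gamma)\BQ T=(1-e_\gamma)V=E_\gamma.
\]
So $T$ contains a lattice $H$ of $E_\gamma$, and the closed group $\Stab(Y)$ contains $\pi\wh H$. This proves (1). As $\pi e_\gamma=e_\gamma$, we have
\[
e_\gamma x+(1-e_\gamma)y=\pi x+(1-\pi)y-\pi(1-e_\gamma)(x-y),
\]
and (2) follows whenever $(1-e_\gamma)(x-y)\in\wh H$.
\end{proof}

\begin{lemma}\label{rational}
Let $Z$ be non-empty, compact, and $F$-automatic. If $\Stab(Z)\not\subseteq N_F$, then some piece of $Z$ has a non-zero period in $V$.
\end{lemma}

\begin{proof}
Let $Y=Z\cap B$ be an $F$-recurrent piece, where $B=r+\wh L$, and let $\varphi$ be a loop with linear part $F^n$. Taking a multiple of a vector in $\Stab(Z)\setminus N_F$ gives $l\in\Stab(Y)\setminus N_F$. Put $\mathfrak s=\BQ\Stab(Y)$. A vector in $\Stab(Y)\cap F^n\wh L$ stabilizes $Y\cap\varphi(B)=\varphi(Y)$, so $F^{-n}\mathfrak s\subseteq\mathfrak s$. Since $F^n$ is a rational polynomial in $F^{-n}$, also $F^n\mathfrak s\subseteq\mathfrak s$.

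By Lemma \ref{criterion}(b) there is $J$, independent of $k$, such that the intersections of $Y$ with the cosets of $F^{nk}\wh L$ fall into at most $J$ classes under translation by $V$. Apply this to the sets
\[
Y\cap(\varphi^k(B)+jl)=\varphi^k(Y)+jl\qquad(0\leq j\leq J).
\]
We obtain $t\in V$ and $1\leq j\leq J$ with
\[
t-jl\in\Stab(\varphi^k(Y))=F^{nk}\Stab(Y)\subseteq\mathfrak s\cap F^{nk}\wh L.
\]
Thus $t\in\mathfrak s$. For large $k$, none of $l,\dots,Jl$ lies in $F^{nk}\wh L$, and then $t\neq0$. A multiple of $t$ is the required period.
\end{proof}

\begin{prop}\label{interior}
Let $Z\subseteq\wh V$ be non-empty, compact, and doubly automatic. If $(Y-Y)\cap V$ spans $V$ for every piece $Y$ of $Z$, then $Z$ has non-empty interior.
\end{prop}

\begin{proof}
We use induction on $\dim V$, the case $V=0$ being trivial.

First suppose that a piece $Y$ has a non-zero period, and let $U$ be the span of its periods. This span depends only on the $\approx$-class of $Y$, so it is invariant under $\Sym(Y)$ and hence stable. Choose a lattice $H$ such that $H\cap U$ consists of periods of $Y$, and a piece $Y'=Y\cap(r+\wh H)$. Then $Y'$ is the full preimage in $r+\wh H$ of its image in $\wh{V/U}$. That image satisfies the hypotheses of the proposition. By induction it has non-empty interior, and so does $Y'$.

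Now suppose that no piece of $Z$ has a non-zero period. We derive a contradiction. Passing to powers of $F$ and $G$, we may assume that $\Gamma\subseteq\Sym(Z)$. Let $\gamma\in\Gamma$ be integral. Apply Lemma \ref{product}(1) to a $\gamma$-recurrent piece, and then Lemma \ref{rational} to this piece, for $F$ and for $G$. We obtain
\begin{equation}\label{neutral}
N_\gamma\cap\wh{E_\gamma}\subseteq N_F\cap N_G.
\end{equation}
Taking $\gamma=F$ and $\gamma=G$ shows that $N_F=N_G$. We may therefore choose $\gamma$ by Lemma \ref{balanced}. Then $V^u_\gamma\neq0$, by \eqref{neutral}. Since $\gamma$ has determinant $\pm1$ on $V^u_\gamma$, it remains only to show that this subspace is stable.

Put $e=e_\gamma$. Let $\delta\in\Gamma$, and put $e'=\delta e\delta^{-1}=e_{\delta\gamma\delta^{-1}}$. Choose a $\gamma$-recurrent piece, a $\delta\gamma\delta^{-1}$-recurrent piece inside it, and a point $z_0$ of the latter. Let $x,y,z\in Z$ lie in a sufficiently small box $B$ around $z_0$. By Lemma \ref{product}(2), the following points successively lie in $Z$ and close to $z_0$:
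\begin{gather*}
x'=ex+(1-e)z,\qquad y'=ey+(1-e)z,\qquad w=e'x'+(1-e')y',\\
ez+(1-e)w=z+(1-e)e'e(x-y).
\end{gather*}
Suppose that $\alpha=(1-e)e'e$ is non-zero. By hypothesis we can find $x,y\in Z$, arbitrarily close to $z_0$, with $x-y\in V\setminus\ker\alpha$. If they are close enough, translation by $\pm\alpha(x-y)$ preserves $B$, and hence preserves $Z\cap B$. This gives a non-zero period, which is impossible. So $(1-e)e'e=0$. Exchanging $e$ and $1-e$ gives $ee'(1-e)=0$. Thus $e$ commutes with $e'$.

The $\Gamma$-conjugates of $e$ are therefore commuting idempotents, and so are finite in number. Hence a power of $F$ and a power of $G$ commute with $e$, and $V^u_\gamma=eV$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localthm}]
Choose a piece $Y_0$ of $Z$ for which the span $W$ of $(Y_0-Y_0)\cap V$ has least dimension. Every piece of $Y_0$ gives the same span, so $W\neq V$ by Proposition \ref{interior}. If $\delta\in\Sym(Y_0)$, a small piece of $\delta Y_0$ is a translate of a piece of $Y_0$, so $\delta W=W$. Thus $W$ is stable.

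Take a $G$-recurrent piece of $Y_0$, and an $F$-recurrent piece $Y$ inside it. By Lemma \ref{centre}, applied to both,
\[
\mathfrak n:=\wh W+\operatorname{span}_\BQ(Y-Y)\subseteq(\wh W+N_F)\cap(\wh W+N_G).
\]
Let $\varphi$ be a loop of $Y$, with linear part $F^n$ and fixed point $c\in V$. Since $\varphi(Y)\subseteq Y$, we have $F^n\mathfrak n\subseteq\mathfrak n$, and $(F^n-1)(y-c)=\varphi(y)-y\in\mathfrak n$ for $y\in Y$. The inverse of $F^n-1$ is a rational polynomial in $F^n$, so $y-c\in\mathfrak n$.
\end{proof}

\section{The Closure of a Doubly Automatic Set}

Call a subset of $\wh V$ \emph{flat} if it is a finite union of sets $v+\wh H$, with $v\in V$ and $H\leq V$ finitely generated of any rank. Pieces of flat sets are flat.

\begin{thm}\label{flat}
The closure in $\wh V$ of a doubly automatic set $A\subseteq\Lambda$ is flat.
\end{thm}

For a compact set $\Sigma$ and a subspace $U\subseteq V$, let $\Sigma[U]$ be the set of $x\in V$ such that $\Sigma$ contains $x+H$ for some lattice $H$ of $U$, but for no lattice of a subspace strictly containing $U$. The operation $\Sigma\mapsto\Sigma[U]$ is local, and the sets $\Sigma[U]$ cover $\Sigma\cap V$.

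\begin{lemma}\label{directions}
Let $P$ be flat. Then $P[U]$ is non-empty for only finitely many $U$, and each $P[U]$ is a finite union of cosets of a lattice of $U$. If $P$ is doubly automatic, every $U$ with $P[U]\neq\emptyset$ is stable.
\end{lemma}

\begin{proof}
Write $P=\bigcup_i(v_i+\wh{H_i})$. A lattice is not covered by finitely many subgroups of smaller rank. So $P$ contains $x+H$ for some lattice $H$ of $U$ if and only if $x\in v_i+H_i$ and $U\subseteq\BQ H_i$ for some $i$. Hence
\[
P[U]=\bigcup_{\BQ H_i=U}(v_i+H_i)\setminus\bigcup_{\BQ H_i\supsetneq U}(v_i+H_i),
\]
which proves the first assertion. The finite set of $U$ with $P[U]\neq\emptyset$ depends only on the $\approx$-class of $P$, so $\Sym(P)$ permutes it. This proves the second.
\end{proof}

The next two lemmas deal with the two ways in which a set can accumulate at the subspace given by Theorem \ref{localthm}. The first uses the Skolem--Mahler--Lech Theorem \cite{Lech}: a linear recurrence sequence over $\BQ$ with infinitely many zeros vanishes on an infinite arithmetic progression.

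\begin{lemma}\label{sparse}
Let $\Phi\subseteq\Lambda$ be finite. A doubly automatic set $X$ contained in both $\bigcup_{n\geq0}F^n\Phi$ and $\bigcup_{n\geq0}G^n\Phi$ is finite.
\end{lemma}

\begin{proof}
The sets $F^{-n}X\cap\Lambda$ are finite in number and each determines the next, so they are eventually periodic in $n$. The same holds for $G$. Hence there is $a\geq1$ such that $F^ax,G^ax\in X$ for all but finitely many $x\in X$.

Fix $k\geq1$. For all but finitely many $x\in X$, the points $F^{ai}G^{aj}x$ with $0\leq i,j\leq k$ lie in $X$. Their norms lie between $C^{-k}\|x\|$ and $C^k\|x\|$, for a constant $C>1$. Since $F$ is expanding and $X\subseteq\bigcup_nF^n\Phi$, this shell contains at most $C'k$ points of $X$, with $C'$ independent of $k$ and $x$. If $(k+1)^2>C'k$, two of the points coincide, say for $(i,j)\neq(i',j')$. Then $y=G^{aj'}x\in X$ satisfies $G^{a(j-j')}y=F^{a(i'-i)}y$.

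If $X$ is infinite, we therefore find $(s,t)\neq(0,0)$ and a non-zero $v\in\Phi$ such that $(G^t-F^s)F^nv=0$ for infinitely many $n$. Apply the Skolem--Mahler--Lech Theorem to the sum of the squares of the coordinates. The equation then holds along an infinite progression. The corresponding vectors $F^nv$ span a non-zero subspace that is invariant under a power of $F$, hence under $F$, and on which $G^t=F^s$. Both maps are expanding, so $st>0$. This contradicts independence.
\end{proof}

For a stable subspace $W\neq V$ and $x\in\Lambda\setminus W$, put
\[
\nu_F(x)=\max\{n\geq0:x\in F^n\Lambda+W\},
\]
and define $\nu_G(x)$ in the same way. These are finite, since $F$ and $G$ are expanding on $V/W$.

\begin{lemma}\label{connect}
Let $U$ and $W\neq V$ be stable subspaces with $U+W=V$. Put $L=U\cap\Lambda$, and let $M\geq1$ be a multiple of $\det F\det G$. Let $\sim$ be the equivalence relation on $\Lambda\setminus W$ generated by the moves
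\[
x\sim x+u\qquad\text{for }u\in MF^{\nu_F(x)}L\cup MG^{\nu_G(x)}L.
\]
Then there is $c$ such that every point is equivalent to one with $\nu_F\leq c$, and such that $x\sim x+h$ whenever $h\in MF^cL$ and $x,x+h\in\Lambda\setminus W$.
\end{lemma}

\begin{proof}
Since $M\Lambda\subseteq F\Lambda\cap G\Lambda$, an $F$-move preserves $\nu_F$ and a $G$-move preserves $\nu_G$. Choose $u\in ML\setminus W$, and put $k=\nu_F(u)+1$. We claim that there is $n_0$ such that, for $n\geq n_0$,
\begin{equation}\label{square}
\nu_F(x),\nu_F(x')\in[n,n+k]\ \text{ and }\ x-x'\in MF^nL\quad\implies\quad x\sim x'.
\end{equation}
Let $m$ be maximal with $MF^{n+k}L\subseteq G^m\Lambda+W$. Some element of $MF^{n+k}L$ has $\nu_G=m$. Adding it to $x$ or $x'$ if necessary, which is an $F$-move, we may assume that $\nu_G(x),\nu_G(x')\leq m$. Suppose that some $w\in MG^mL$ lies outside $F^n\Lambda+W$. Then $\nu_F(x+w)<n$, and so
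\[
x\sim x+w\sim x'+w\sim x'
\]
by a $G$-move, an $F$-move, and a $G$-move. If there is no such $w$, let $\Lambda'$ be the image of $\Lambda$ in $V/W$, and choose $q\geq1$ with $q\Lambda\subseteq L+W$. With $M'=qM|\det F|^k$, we have $M'F^n\Lambda'\subseteq G^m\Lambda'$ and $M'G^m\Lambda'\subseteq F^n\Lambda'$. By Lemma \ref{apart} this happens for only finitely many $n$, which proves the claim.

Put $u_j=F^ju\in MF^jL$, so that $\nu_F(u_j)=j+k-1$, and let $c=n_0+k-1$. If $\nu_F(x)=n>c$, then $\nu_F(x+u_j)=j+k-1$ for $j\leq n-k$. Thus \eqref{square} gives
\[
x\sim x+u_{n-k}\sim x+u_{n-k-1}\sim\cdots\sim x+u_{n_0},
\]
and the last point has $\nu_F=c$. Now let $h\in MF^cL$. If $\nu_F(x)\leq c$, then $x\sim x+h$ is a single move. Otherwise $\nu_F(x+h)>c$ as well, and $x\sim x+u_{n_0}\sim x+h+u_{n_0}\sim x+h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We use induction on $\dim V$, the case $V=0$ being trivial. By Lemma \ref{closure} and the inductive hypothesis, the theorem holds for sets lying in finitely many translates of proper stable subspaces.

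Let $\Sigma$ be the closure of $A$. Call a point of $\Sigma$ \emph{singular} if it lies in no flat piece of $\Sigma$. The set $Z$ of singular points is compact, and it is doubly automatic by \eqref{local}. It has empty interior, because interior points of $\Sigma$ are not singular. By compactness, $\Sigma$ is flat if and only if $Z=\emptyset$.

Suppose that $Z\neq\emptyset$, and apply Theorem \ref{localthm}. After intersecting $A$ with a box, translating, and rescaling $\Lambda$, we have
\[
\emptyset\neq Z\subseteq(\wh W+N_F)\cap(\wh W+N_G)
\]
for a stable subspace $W\neq V$. We will reach a contradiction by showing that $\Sigma$ is flat.

Put $A_U=\Sigma[U]\setminus W\subseteq\Lambda$. No point of $\Lambda\setminus W$ lies in $\wh W+N_F$. So each point of $A_U$ lies in a flat piece of $\Sigma$, and Lemma \ref{directions} shows that $U$ is stable whenever $A_U\neq\emptyset$. For such $U$, the set $A_U$ is doubly automatic by \eqref{local}.

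The set $\Omega=\wh\Lambda\setminus(F\wh\Lambda+\wh W)$ is a finite union of boxes and is disjoint from $\wh W+N_F$. Let $K$ be a bounded set of representatives for $W/(W\cap\Lambda)$. The sets
\[
P_{n,r}=(F^{-n}\Sigma-r)\cap\Omega\qquad(n\geq0,\ r\in K)
\]
are finite in number, by Lemma \ref{criterion}(b). They are flat, because the singular set of $F^{-n}\Sigma-r$ is $F^{-n}Z-r\subseteq\wh W+N_F$. Each $x\in\Lambda\setminus W$ can be written as $x=F^n(y+r)$, with $n=\nu_F(x)$, $y\in\Lambda\cap\Omega$ and $r\in K$. For stable $U$ we then have
\[
x\in A_U\iff y\in P_{n,r}[U].
\]
The same reasoning applies to $G$. By Lemma \ref{directions}, only finitely many $A_U$ are non-empty, and each has the following two properties.
\begin{enumerate}
\item[(i)] For some finite $\Phi\subseteq\Lambda$, the set $A_U$ lies in $\bigcup_{n\geq0}F^n\Phi+U+W$ and in $\bigcup_{n\geq0}G^n\Phi+U+W$.
\item[(ii)] For some multiple $M$ of $\det F\det G$, membership in $A_U$ is unchanged by the moves of Lemma \ref{connect}.
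\end{enumerate}

If $U+W\neq V$, then (i) and Lemma \ref{sparse} show that $A_U$ has finite image in $V/(U+W)$. So the closure of $A_U$ is flat, by induction.

If $U+W=V$, take $c$ from Lemma \ref{connect}. The set $\wh\Lambda\setminus(F^{c+1}\wh\Lambda+\wh W)$ is a finite union of boxes missing $Z$, so its intersection with $\Sigma$ is flat. Hence the points of $A_U$ with $\nu_F\leq c$ lie in finitely many translates of $U$. Moves stay within translates of $U$, so by (ii) the same is true of all of $A_U$. By Lemma \ref{connect} again, $A_U$ is obtained by removing $W$ from finitely many cosets of $H=MF^c(U\cap\Lambda)$. Since $H\not\subseteq W$, this removal does not change their closures. So the closure of $A_U$ is again flat.

Finally, $A\cap W$ has flat closure by induction, and $A\subseteq(A\cap W)\cup\bigcup_UA_U\subseteq\Sigma$. Thus $\Sigma$ is flat.
\end{proof}

\section{Characterizing the Sets Automatic in Both Bases}

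We now drop the standing assumption of independence. Polyhedral sets are Presburger definable, and they are doubly automatic by Lemma \ref{closure}. So Theorem \ref{main}(1), and Theorem \ref{single} (with $G=F$), both follow from the next statement.

\begin{prop}\label{final}
Let $A\subseteq\BZ^d$ be doubly automatic. If $F$ and $G$ are independent, or if $A$ is Presburger definable, then $A$ is $(F,G)$-polyhedral.
\end{prop}

Call a set \emph{small} if it lies in finitely many translates of proper stable subspaces. For $t\in\BZ^d$, put $D_t=A\mathbin{\triangle}(A-t)$. Under either hypothesis, $D_t$ is doubly automatic and has flat closure. In the first case this is Theorem \ref{flat}. In the second it holds because the closure of $v+\BN w_1+\cdots+\BN w_k$ is $v+\wh H$, where $H=\sum_i\BZ w_i$.

\begin{lemma}\label{boundary}
Under the hypotheses of Proposition \ref{final}, there is $M\geq1$ such that $D_t$ is small for all $t\in M\BZ^d$.
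\end{lemma}

\begin{proof}
The interior $O_t$ of the closure of $D_t$ is a finite union of boxes. If $O_t=\emptyset$, then $D_t$ is small by Lemma \ref{directions}. For $s,s'\in\BZ^d$, write $s\equiv s'$ if $s\notin O_{s'-s}$. This says that $(A-s)\mathbin{\triangle}(A-s')$ is nowhere dense in some box around $0$, so $\equiv$ is an equivalence relation.

It has finitely many classes. Indeed, let $J$ be the number of sets in Lemma \ref{criterion}(b) when $H=\BZ^d$ and $K$ is the unit ball. Given $J+1$ points $s$, all the vectors $F^{-n}s$ lie in $K$ for large $n$. Two of the sets $A-s$ then agree on $F^n\BZ^d$.

Let $s_1,\dots,s_k$ represent the classes, and let $H_1\subseteq\BZ^d$ be a lattice of common periods of the sets $O_{s_j-s_i}$. For $h\in H_1$, the points $s_i+h$ are pairwise inequivalent, so they represent all the classes. Hence, for some $R$, every ball of radius $R$ meets every class. Any two equivalent points are therefore joined by a chain in their class with steps of length at most $3R$.

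Let $H_2\subseteq\BZ^d$ be a lattice of common periods of the $O_t$ with $\|t\|\leq3R$. Translation by $H_2$ preserves such chains, so it permutes the $k$ classes. Thus $s\equiv s+t$ for all $s\in\BZ^d$ and $t\in k!H_2$, and $O_t=\emptyset$ for these $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{final}]
We use induction on $d$, the case $d=0$ being trivial. Cutting a set along translates of proper stable subspaces, we see from the inductive hypothesis that a small doubly automatic set is polyhedral, provided that it is Presburger definable or that $F$ and $G$ are independent. Take $M$ from Lemma \ref{boundary}.

We first show that $A$ is Presburger definable when $F$ and $G$ are independent. Let $t\in M\BZ^d$. Then $D_t$ and $D_t\setminus A$ are polyhedral, hence definable. For $j\geq0$, we have $y+jt\in A$ if and only if one of the following holds:
\begin{itemize}
\item $y\in A$, and none of $y,y+t,\dots,y+(j-1)t$ lies in $D_t$;
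\item the last of these points that lies in $D_t$ lies in $D_t\setminus A$.
\end{itemize}
So if $X$ and $A\cap X$ are definable, then so is $A\cap(X+\BN t)$. Start with $X=\{0,\dots,M-1\}^d$, and let $t$ run through $\pm M$ times the standard basis vectors. This shows that $A$ is definable.

In either case, then, $A$ is a Boolean combination of congruences modulo $M$ (after replacing $M$ by a multiple) and inequalities $\ell_i(x)\leq b_i$, with non-zero integral forms $\ell_i$. The hyperplanes $\ker\ell_i$ cut $\BR^d$ into open chambers. For each chamber $C$ there is an $M\BZ^d$-periodic set $P_C$ that agrees with $A$ at the integer points of $C$ where all $|\ell_i(x)|>|b_i|$.

Suppose that $C$ and $C'$ share a wall in a hyperplane $\Pi$, and that $P_C\neq P_{C'}$. Choose $x\in P_C\mathbin{\triangle}P_{C'}$ and $t\in M\BZ^d$ so that $x$ and $x+t$ lie far from $\Pi$, on the sides of $C$ and $C'$ respectively. Then $x+y\in D_t$ for all $y\in M\BZ^d\cap\Pi$ lying deep enough inside the wall. These points are not covered by finitely many proper affine subspaces of $x+\Pi$. As $D_t$ is small, $\Pi$ is stable.

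Consequently $P_C$ depends only on the position of $C$ relative to the stable hyperplanes among the $\ker\ell_i$. So there is a polyhedral set $A'$ that agrees with $A$ wherever all $|\ell_i(x)|>|b_i|$. The set $A\mathbin{\triangle}A'$ is definable and doubly automatic, and it lies in finitely many affine hyperplanes. Its closure is therefore flat with empty interior, so it is small by Lemma \ref{directions}. By induction it is polyhedral, and hence so is $A$.
\end{proof}

It remains to treat dependent pairs.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Use the notation of Definition \ref{maindef}, and put $\Lambda_n=F^{an}\Lambda'=G^{bn}\Lambda'$. For non-zero $x\in\Lambda'$, let $\nu(x)$ be the largest $n$ with $x\in\Lambda_n$. Then $\nu(F^ax)=\nu(G^bx)=\nu(x)+1$. Let $A'$ be the set of non-zero $x$ with $\nu(x)$ even, and let $A$ be its preimage in $L=W\cap\BZ^d$.

For $r\in L$, consider the set $\{x\in L:F^{2an}x+r\in A\}$. It is $\emptyset$ or $L$ if the image of $r$ is not in $\Lambda_{2n}$, and it is a translate of $A$ otherwise. By Lemma \ref{criterion}(c) and Lemma \ref{closure}(2), $A$ is $F$-automatic. In the same way it is $G$-automatic.

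If $A$ were Presburger definable, so would $A'$ be. Then, for some $M$, the set $A'$ would agree with an $M\Lambda'$-periodic set on arbitrarily large balls. Choose non-zero $x,x'\in M\Lambda'$ with $\nu(x)$ even and $\nu(x')$ odd. For large $n$, the coset $x+M\Lambda_n$ lies in $A'$ and the coset $x'+M\Lambda_n$ misses it. Both lie in $M\Lambda'$ and meet every sufficiently large ball, a contradiction.
\end{proof}

\section{Examples and Applications}

A sequence on $\BZ^d$ is \emph{ultimately periodic} if it agrees, outside a finite set, with a sequence whose group of periods has finite index.

\begin{cor}\label{periodic}
Let $d\geq2$, and let $F,G\in M_{d\times d}(\BZ)$ be expanding. The sequences automatic in both bases are exactly the ultimately periodic ones if and only if both of the following hold:
\begin{itemize}
\item the only stable subspaces are $0$ and $\BQ^d$;
\item there are no $a,b\geq1$ with $F^{an}\BZ^d=G^{bn}\BZ^d$ for all $n$.
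\end{itemize}
\end{cor}

\begin{proof}
Under these conditions $F$ and $G$ are independent, and the polyhedral sets are the Boolean combinations of points and cosets of lattices. Apply Theorem \ref{main}(1) to each fibre of the sequence. If $W$ is any other stable subspace, then $W\cap\BZ^d$ is doubly automatic but not ultimately periodic. If the second condition fails, use Theorem \ref{main}(2).
\end{proof}

For a dependent pair, $F^a$ and $G^b$ have determinants of equal absolute value on $\Lambda'$, and this value exceeds $1$. This gives two convenient tests.

\begin{cor}
Theorem \ref{main}(1) applies to expanding $F$ and $G$ in each of the following cases:
\begin{itemize}
\item $\det F$ and $\det G$ are coprime;
\item the eigenvalues of $F$ all have modulus $\lambda$, those of $G$ all have modulus $\mu$, and $\lambda,\mu$ are multiplicatively independent.
\end{itemize}
\end{cor}

The second case contains the Cobham--Semenov Theorem. It also shows that, of the hypotheses used in \cite{Burnett} to obtain Presburger definability, only the one on moduli is needed.

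\begin{cor}
Let $\CO$ be an order in a number field $K$. Let $\alpha,\beta\in\CO$ have all conjugates of modulus greater than $1$, and let them act on $\CO^k$ by multiplication. They are independent if and only if no $\alpha^a/\beta^b$ with $a,b\geq1$ is an algebraic unit. Suppose that this holds, and put $K_0=\bigcap_{a\geq1}\BQ(\alpha^a,\beta^a)$.
\begin{itemize}
\item If $K_0=\BQ$, the subsets of $\CO^k$ automatic in both bases are exactly the Presburger definable sets.
\item If $K_0\neq\BQ$, they are exactly the Boolean combinations of cosets of subgroups whose $\BQ$-span is a $K_0$-subspace of $K^k$.
\end{itemize}
\end{cor}

\begin{proof}
If the bases are dependent, some $\alpha^a/\beta^b$ acts as an automorphism of a non-zero lattice, so it is a unit. Conversely, if it is a unit, then a power of it lies in $\CO^\times$, and the bases are dependent. The field $K_0$ equals $\BQ(\alpha^a,\beta^a)$ for all sufficiently divisible $a$, so the stable subspaces are the $K_0$-subspaces. If $K_0=\BQ$, every subspace is stable. Otherwise no stable subspace has codimension one in another, so the forms $\ell$ in Definition \ref{maindef} vanish. Now apply Theorem \ref{main}(1).
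\end{proof}

The case $k=1$, $K_0=K\neq\BQ$ is the theorem of Chiera and Safer \cite{CS}, which contains that of \cite{BFY} and the conjecture of \cite{HS}. We finish with three non-commuting pairs.

\begin{ex}
The matrices
\[
F=\begin{pmatrix}2&-1\\1&2\end{pmatrix},\qquad G=\begin{pmatrix}1&-2\\1&3\end{pmatrix}
\]
have the same eigenvalues $2\pm i$. No positive power of $2+i$ is real, so there is no stable line. Modulo $5$, every positive power of $F$ has image spanned by $(2,1)$, and every positive power of $G$ has image spanned by $(1,1)$. By Corollary \ref{periodic}, a sequence automatic in both bases is ultimately periodic.
\end{ex}

\begin{ex}
Neither of the matrices
\[
F=\begin{pmatrix}2&1\\0&2\end{pmatrix},\qquad G=\begin{pmatrix}3&0\\1&3\end{pmatrix}
\]
is diagonalizable. Their determinants are coprime, and their powers have no common invariant line. So again only ultimately periodic sequences are automatic in both bases.
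\end{ex}

\begin{ex}
The quotients in Definition \ref{maindef} cannot be omitted. For
\[
F=\begin{pmatrix}2&1\\0&5\end{pmatrix},\qquad G=\begin{pmatrix}3&0\\0&5\end{pmatrix},
\]
the non-zero stable subspaces are $\BQ\times\{0\}$ and $\BQ^2$, and on each the two determinants are multiplicatively independent. However, both matrices act as $5$ on the quotient by the first. The set of $(x,y)$ with $y\neq0$ and $v_5(y)$ even is automatic in both bases, and is not Presburger definable.
\end{ex}

\end{document}
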